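# Optimal $C^{1,1}$ regularity for the Dirichlet problem for degenerate Hessian equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet problem for $\sigma_k(D^2u)=f\ge0$, with general boundary data, has a solution in $C^{1,1}(\overline\Omega)$ under the sharp condition $f^{1/(k-1)}\in C^{1,1}(\overline\Omega)$, for every $2\le k\le n$. This solves a problem of Ivochkina, Trudinger and Wang. We also show that convexity of the boundary can be replaced by the existence of a strict subsolution. This holds both in the sharp theorem and in Krylov's $C^{1,1}$ theorem for concave functions of the eigenvalues of the real or complex Hessian.

## 1. Introduction

Chu and McCleerey [CM] proved a real Hessian estimate for degenerate concave equations on closed Hermitian manifolds. For the $k$-Hessian operator it requires two derivatives of $f^{1/k}$. When there is a boundary, it bounds the Hessian only in terms of its unknown boundary values. We study the boundary estimate on Euclidean domains, together with the sharp condition on $f$.

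For a real symmetric $n\times n$ matrix $A$, let $\sigma_j(A)$ be the $j$-th elementary symmetric function of its eigenvalues. Let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. Consider
$$
D^2u\in\overline{\Gamma}_k,\quad \sigma_k(D^2u)=f\ \text{ a.e. in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega. \tag{1.1}
$$
The boundary is *uniformly $(k-1)$-convex* if the first $k-1$ elementary symmetric functions of its principal curvatures are positive.

### Previous results

On such domains, Caffarelli, Nirenberg and Spruck [CNS] solved (1.1) for smooth $f>0$. Krylov [Kr] obtained $u\in C^{1,1}(\overline\Omega)$ when $f^{1/k}\in C^{1,1}$. Ivochkina, Trudinger and Wang [ITW] simplified his proof and asked whether $f^{1/(k-1)}\in C^{1,1}$ suffices. No larger exponent is possible [Wa1, DPZ]. The following cases were known:

- $k=n$, by P. Guan [PG1] for $\varphi=0$ and by Guan, Trudinger and Wang [GTW] in general;
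- $\varphi=0$, by Dong [Do];
- an a priori estimate for convex solutions, by Jiao and Wang [JW];
- an a priori estimate assuming $\Delta u\ge1$, by Lyu [Ly1];
- $k=2$, by Lyu [Ly2] in October 2026.

To my knowledge the problem was open for every $3\le k\le n-1$.

### New results

**Theorem A.** *Let $2\le k\le n$, let $\Omega\subset\mathbb R^n$ be a bounded $C^{3,1}$ domain, and let $\varphi\in C^{3,1}(\overline\Omega)$. Let $f\ge0$ satisfy $f^{1/(k-1)}\in C^{1,1}(\overline\Omega)$. Assume that*

1. *$\partial\Omega$ is uniformly $(k-1)$-convex, or, more generally,*
2. *there is $\underline u\in C^{3,1}(\overline\Omega)$, equal to $\varphi$ on $\partial\Omega$, with $D^2\underline u\in\Gamma_k$ and $\sigma_k(D^2\underline u)>f$ on $\overline\Omega$.*

*Then (1.1) has a unique solution $u\in C^{1,1}(\overline\Omega)$.*

We do not assume that $f^{1/(k-1)}$ has a nonnegative $C^{1,1}$ extension beyond $\overline\Omega$.

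For the second theorem, let $\Gamma\subsetneq\mathbb R^n$ be an open symmetric convex cone containing the positive orthant. Let $G\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ be symmetric and concave, with $\partial_iG>0$ in $\Gamma$ and $G=0$ on $\partial\Gamma$. Write $\mathcal Hu$ for the real Hessian on $\mathbb R^n$ or the complex Hessian on $\mathbb C^n$, and $\lambda(\cdot)$ for eigenvalues.

**Theorem B.** *Let $\Omega$ be any bounded $C^{3,1}$ domain in $\mathbb R^n$ or $\mathbb C^n$. Let $\chi$ be a $C^{1,1}$ field of symmetric, respectively Hermitian, matrices on $\overline\Omega$, and let $0\le h\in C^{1,1}(\overline\Omega)$. Suppose $\underline u\in C^{3,1}(\overline\Omega)$ satisfies $\lambda(\chi+\mathcal H\underline u)\in\Gamma$ and $G(\lambda(\chi+\mathcal H\underline u))>h$ on $\overline\Omega$. Then there is a unique $u\in C^{1,1}(\overline\Omega)$ with*
$$
\lambda(\chi+\mathcal Hu)\in\overline\Gamma,\quad G(\lambda(\chi+\mathcal Hu))=h\ \text{ a.e.},\qquad u=\underline u\ \text{ on }\partial\Omega .
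$$

Theorem B bounds the full real Hessian. It covers the complex Monge–Ampère, Hessian and Hessian quotient equations, including their homogeneous versions.

Krylov's theorem requires a strict convexity or pseudoconvexity condition on $\partial\Omega$; see [Kr, ITW, DS]. Without one, such bounds were, to my knowledge, available only for special equations or boundaries. Examples are the real Monge–Ampère equation [BG], Levi-flat boundaries [CTW], and ring domains as in [PG2]. We do not claim the exponent $1/(k-1)$ in the complex case.

### Method

We follow the two-step scheme of [Kr, ITW]: a weak interior estimate, then a barrier for second derivatives along infinitesimal rotations. Put $g=f^{1/(k-1)}$. Differentiating the equation twice produces an error $1/g$. Ellipticity absorbs this error only where $D^2u$ is not small, but the barrier may be touched where $D^2u$ is arbitrarily small. There are three new ingredients.

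1. Lemma 1 shows that the concavity term rules out such a contact, provided the tested second derivative is positive and has a suitably small tangential gradient.
2. We test the combination of second derivatives given by the linearized operator at the worst boundary point. Lemma 5 proves the required positivity and gradient bound for it.
3. Lemma 3 uses a weight in which the uncontrolled boundary curvature term cancels. This removes convexity.

Throughout, $A\cdot B=\operatorname{tr}(AB)$ and $|A|^2=A\cdot A$. Subscripts on functions denote directional derivatives.

## 2. An inequality for $\sigma_k$

Let $A\in\Gamma_k$, $k\ge2$, have eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. We use these standard facts [Gå, CNS, Wa2].

* **(G1)** The restriction of $A$ to a subspace of codimension $j<k$ lies in $\Gamma_{k-j}$. Also $|A|\le\operatorname{tr}A$, $\lambda_k\ge0$ and $\lambda_n\ge-n\lambda_k$. The same statements hold for the closed cones.
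* **(G2)** $\sigma_j\ge\lambda_1\cdots\lambda_j$ for $j<k$, and $\sigma_{j-1}/\sigma_j\le C\sigma_{k-1}/\sigma_k$ for $j\le k$.
* **(G3)** $(\sigma_k/\sigma_l)^{1/(k-l)}$ is concave on $\Gamma_k$ for $0\le l<k$. Moreover $D\sigma_k(A)\cdot B\ge0$ for $B\in\overline\Gamma_k$.
* **(G4)** For symmetric $X$ there are real numbers $m_1\le\dots\le m_k$ with $\sigma_k(A+tX)=\sigma_k(A)\prod_i(1+tm_i)$. Both $X-m_1A$ and $m_kA-X$ lie in $\overline\Gamma_k$.

Write
$$
\sigma_k(A)=g^{k-1},\qquad a=D\log\sigma_k(A),\qquad \Theta=g\operatorname{tr}a=(n-k+1)\,\sigma_{k-1}/g^{k-2}.
$$
By (G2), $\sigma_j\le C\Theta^{k-j}g^{j-1}$. In particular,
$$
g\le C\Theta^k,\qquad |A|\le C\Theta^{k-1},\qquad \sigma_2(A)\le C\Theta^{k-2}g. \tag{2.1}
$$
Define
$$
\beta(X)=\frac{g\,a\cdot X}{k-1}=\frac g{k-1}\sum_i m_i,\qquad Q(X)=g\sum_i m_i^2-(k-1)\frac{\beta(X)^2}{g}.
$$

**Lemma 1.** *Let $b=\sum_j\xi_j\otimes\xi_j$ satisfy $\operatorname{tr}b\le C_0$ and $S:=b\cdot A>0$. Put $N=(\sum_j|A\xi_j|^2)^{1/2}$. If $k=2$, assume also that for some unit vector $\nu$,*
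$$
\Big|b-\frac{I-\nu\otimes\nu}{n-1}\Big|^2\le \frac{C_0S}{|A|}. \tag{2.2}
$$
*Let $X$ be symmetric, put $\beta=\beta(X)$, and assume one of the following:*

* **(H1)** $\beta^2\le C_0g$;
* **(H2)** $\beta^2\le C_0S\min(1,|A|)$ *and* $|\beta|\,|b\cdot X|\le C_0S$.

*Then, with $C=C(n,C_0)$:*

**(a)** $Q(X)\ge-C(1+\Theta)$.

**(b)** *If $\Theta\le1$ and $|b\cdot X|\le C_0(\sqrt{KS}+N)$ for some $K\ge1$, then $|X\xi_j|^2\le C(K+Q(X)_+)$ for all $j$.*

*Proof.* **Step 1: a decomposition.** Write $X=\mu A+Y$ with $\operatorname{tr}Y=0$. The numbers in (G4) for $Y$ are $m_i-\mu$. Hence
$$
\beta(Y)=\beta-\tfrac k{k-1}g\mu,\qquad Q(X)=R^2-2\mu\beta,\quad\text{where } R^2:=Q(Y)+\tfrac k{k-1}g\mu^2. \tag{2.3}
$$
We claim that
$$
Q(Y)\ge g|Y|^2/\sigma_2(A). \tag{2.4}
$$
As in [GLL], we use concavity of a quotient. Put $l_j(t)=\log\sigma_j(A+tY)$. At $t=0$ we have $Q(Y)/g=-l_k''-(l_k')^2/(k-1)$ and $-l_2''=(l_2')^2+|Y|^2/\sigma_2$. This proves (2.4) for $k=2$. For $k\ge3$, (G3) and Cauchy–Schwarz give
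$$
-l_k''\ge \frac{|Y|^2}{\sigma_2}+(l_2')^2+\frac{(l_k'-l_2')^2}{k-2}\ge\frac{|Y|^2}{\sigma_2}+\frac{(l_k')^2}{k-1},
$$
which is (2.4).

**Step 2: the case where $k=2$ or $\Theta\le1$.** By (2.1), $\sigma_2\le Cg$. So
$$
|Y|+|\mu|\sqrt g\le CR .
$$
Put $\hat S=S$ if $k=2$ and $\hat S=S+\lambda_2$ if $k\ge3$. Let $\theta=(\hat S/|A|)^{1/2}$. We show that
$$
N\le C\theta|A|,\qquad |\mu|\hat S\le|b\cdot X|+C\theta(1+R). \tag{2.5}
$$

*Suppose $k\ge3$.* Let $e$ be a unit eigenvector for $\lambda_1$. Since $|\lambda_i|\le C\lambda_2$ for $i\ge2$, we have $\lambda_1b(e,e)\le S+C\lambda_2$. Thus $b(e,e)\le C\theta^2$, and the bound on $N$ follows.

By (G2), $\lambda_1\lambda_2\le Cg$. Hence $\lambda_2/\sqrt g\le C\theta$ and $\lambda_2/g\le C/|A|$. Let $m=\max_i|m_i-\mu|$. By (2.3),
$$
m\le C(R/\sqrt g+|\beta|/g).
$$
The matrices $mA\pm Y$ lie in $\overline\Gamma_k$, so their restrictions to $e^\perp$ lie in $\overline\Gamma_2$. The norm of each restriction is at most its trace. Therefore, under either (H1) or (H2),
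$$
\big|Y|_{e^\perp}\big|\le Cm\lambda_2\le C\theta(1+R).
$$
It follows that $|b\cdot Y|\le C\sqrt{b(e,e)}\,|Y|+C\big|Y|_{e^\perp}\big|\le C\theta(1+R)$. Since $\mu S=b\cdot X-b\cdot Y$ and $|\mu|\lambda_2\le C\theta R$, we obtain (2.5).

*Suppose $k=2$.* Put $s=\operatorname{tr}(A|_{\nu^\perp})$ and $A'=A-\sigma_1\nu\otimes\nu$. Then
$$
|A'|^2+2g=2\sigma_1s. \tag{2.6}
$$
Let $b'$ be the matrix on the left of (2.2). We have
$$
S=\frac s{n-1}+\sigma_1b(\nu,\nu)+b'\cdot A',\qquad |b'\cdot A'|\le C\sqrt{sS}.
$$
So $s+\sigma_1b(\nu,\nu)\le CS$. Consequently $|A'|$, $\sqrt g$, $N$ and $|\beta|$ are all at most $C\theta|A|$.

Since $Y$ is traceless, $-A\cdot Y=\beta(Y)=\beta-2g\mu$. Thus
$$
\sigma_1|Y(\nu,\nu)|\le|\beta|+2g|\mu|+|A'||Y|\le C\theta|A|(1+R).
$$
Hence $|b\cdot Y|\le|Y(\nu,\nu)|+|b'||Y|\le C\theta(1+R)$, and (2.5) follows.

Now $|\mu\beta|\le C(1+R)$. This is immediate under (H1), and follows from (2.5) under (H2). By (2.3),
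$$
Q(X)\ge R^2/2-C,
$$
which proves (a) in this case. Under the assumptions of (b) we have $|A|\le C$, and (2.5) gives
$$
|X\xi_j|\le C|Y|+|\mu|N\le CR+C\theta^{-1}\big(|b\cdot X|+\theta(1+R)\big)\le C(R+\sqrt K).
$$
This proves (b).

**Step 3: part (a) for $k\ge3$ and arbitrary $\Theta$.** Under (H1), $Q(X)\ge-C$ by definition. Assume (H2). Replacing $X$ by $-X$ if necessary, assume $\beta\ge0$. Cauchy–Schwarz applied to $m_2,\dots,m_k$ gives $Q(X)\ge-2m_1\beta$. So we may assume $m_1>0$.

Put $Z=X-m_1A$ and $m=\sum_i m_i=(k-1)\beta/g$. Then $Z$ and $mA-Z$ lie in $\overline\Gamma_k$. Their restrictions to the span $V$ of the eigenvectors for $\lambda_{k-1},\dots,\lambda_n$ lie in $\overline\Gamma_2$. Therefore $\big|Z|_V\big|\le Cm\lambda_{k-1}$.

By the min–max principle, $\lambda_{k-1}(Z)\le Cm\lambda_{k-1}$. By (G1), $Z\ge-Cm\lambda_{k-1}I$. Hence
$$
m_1S=b\cdot X-b\cdot Z\le|b\cdot X|+C\beta\lambda_{k-1}/g,
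$$
and (H2) yields
$$
m_1\beta\le C+C\min(1,|A|)\,\lambda_{k-1}/g .
$$
If $\lambda_{k-1}\le g$, the right side is bounded. Otherwise (G2) gives $\Theta\ge c|A|(\lambda_{k-1}/g)^{k-2}\ge c|A|\lambda_{k-1}/g$. In both cases (a) follows. ∎

## 3. The a priori estimate: setting and first steps

Let $d$ be the real dimension, $n$ or $2n$. Both equations can be written in terms of the real Hessian as
$$
F(\chi+D^2u)=h. \tag{3.1}
$$
Here $F$ is smooth and concave on an open convex cone $\mathcal C$ of real symmetric $d\times d$ matrices of positive trace. Its derivative $DF$ is positive definite, and $F$ is invariant under $O(n)$ or $U(n)$. There are two cases.

* **Case A.** $F=\log\sigma_k$, $\mathcal C=\Gamma_k$, $\chi=0$, and $h=(k-1)\log g$ with $g>0$.
* **Case B.** $F=G\circ\lambda$. In the complex case, $F$ is applied to the Hermitian part of a real form.

**Theorem C.** *Let the domain and all data be smooth. Suppose that, for some $\delta>0$,*
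$$
\chi+D^2\underline u-\delta I\in\mathcal C,\qquad F(\chi+D^2\underline u-\delta I)\ge h+\delta\quad\text{on }\overline\Omega. \tag{3.2}
$$
*Let $u\in C^\infty(\overline\Omega)$ solve (3.1), with $\chi+D^2u\in\mathcal C$ on $\overline\Omega$ and $u=\underline u$ on $\partial\Omega$. Then $\|u\|_{C^2(\overline\Omega)}\le C$. The constant depends only on $n$, $\delta$, the $C^4$ geometry of $\Omega$, $\|\underline u\|_{C^4}$, and either $\|g\|_{C^2}$ (Case A) or $\|h\|_{C^2}+\|\chi\|_{C^2}$ (Case B).*

The proof occupies Sections 3–6. Positive constants $c,C$ and the symbol $O(\cdot)$ depend only on these data.

Let $a=DF(\chi+D^2u)$, $L=a^{ij}\partial_{ij}$ and $\mathcal F=1+\operatorname{tr}a$. Let $\rho$ be a defining function with bounded $C^4$ norm, equal to the distance to $\partial\Omega$ near $\partial\Omega$ and comparable to it in $\Omega$.

Concavity and (3.2) give $L(u-\underline u)\le-\delta\mathcal F$, so $u\ge\underline u$. Since $\Delta u\ge-C$, we also have $u-\underline u\le C\rho$. Subtract a small fixed multiple of $\rho$ from $\underline u$. Then $v=u-\underline u$ satisfies
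$$
c\rho\le v\le C\rho,\qquad Lv\le-c\mathcal F. \tag{3.3}
$$
On $\partial\Omega$ we have $\nabla v=q\nabla\rho$ with $c\le q\le C$.

### Differentiating the equation

In Case A,
$$
|\nabla g|^2\le Cg/\rho,\qquad g_\xi\ge-C\sqrt g\,|\xi|\ \text{ if }\rho_\xi\ge0,\qquad |g_\xi|\le C\sqrt g\,|\xi|+|\rho_\xi||\nabla g|. \tag{3.4}
$$
To see this, note that a nonnegative function $\phi$ on $[0,s_0]$ with bounded second derivative satisfies $-\phi'(0)\le\phi(0)/s+Cs$ for $0<s\le s_0$. Take $s=\min(s_0,\sqrt{\phi(0)})$. Applying this on segments of length comparable to $\rho$, and using $|\nabla g|\le C$, gives the first bound. Near $\partial\Omega$, apply it on inward normal segments and on geodesics of the level sets of $\rho$ to get the other two. Away from $\partial\Omega$ they follow from the first.

By (2.1), we also have $g^{-1/2}\le C\mathcal F$ in Case A.

A *Killing field* will mean a field $\tau=t+Px$, where $P$ is in the Lie algebra of the invariance group. All Killing fields below have bounded coefficients. Differentiating (3.1) along the flow of $\tau$ gives, in both cases,
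$$
|L(\tau u)|\le C\mathcal F\Big(1+\frac{|\tau\rho|}{\sqrt v}\Big),\qquad L(\tau u)\ge-C\mathcal F\ \text{ where }\tau\rho\ge0. \tag{3.5}
$$
Differentiating twice gives
$$
L(\tau\tau u)\ge-C\mathcal F\qquad\text{in Case B}. \tag{3.6}
$$
In Case A, with $A=D^2u$ and $X=D^2(\tau u)$, it gives the identities
$$
\beta(X)=\tau g,\qquad g\,L(\tau\tau u)=Q(X)+(k-1)\tau\tau g. \tag{3.7}
$$

Since $L\sqrt v\le-c\mathcal F/\sqrt v$, the maximum principle applied to $\pm u_i-C\sqrt v$ shows that $|\nabla u|\le C$.

### Tangential fields

Put the origin at any boundary point, and let $\nu=\nabla\rho(0)$. For a small fixed $c_0>0$, the function
$$
\psi=v+c_0|x|^2
$$
satisfies $L\psi\le-c\mathcal F$.

For $t\perp\nu$, the vector $t^*=D^2\rho(0)t$ is orthogonal to $\nu$. The invariance group is transitive on spheres, so its Lie algebra contains $P$ with $P\nu=t^*$ and $|P|\le C|t|$. In the real case we take
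$$
Px=(\nu\cdot x)t^*-(t^*\cdot x)\nu. \tag{3.8}
$$
We call $\tau=t+Px$ the field *associated with* $t$. Taylor expansion gives $\tau\rho=O(|x|^2)$.

**Lemma 2.** *For these fields, $|\tau v|\le C\psi$ in $\Omega$. On $\partial\Omega$,*
$$
D^2u=u_{\rho\rho}\,\nabla\rho\otimes\nabla\rho+O(1),\qquad u_{\rho\rho}:=D^2u(\nabla\rho,\nabla\rho)\ge-C. \tag{3.9}
$$
*Moreover, $\psi_\nu\ge c$ in a neighborhood of $0$ in $\overline\Omega$ of fixed size.*

*Proof.* By (3.5), $|L(\tau v)|\le C\mathcal F\sqrt{\psi/v}$. Concavity of the geometric mean gives $L\sqrt{v\psi}\le-c\mathcal F\sqrt{\psi/v}$. On $\partial\Omega$ we have $|\tau v|=q|\tau\rho|\le C\psi$. The maximum principle gives
$$
|\tau v|\le C(\psi+\sqrt{v\psi})\le C\psi.
$$
Hence $|\nabla(\tau v)(0)|\le C$, so $|D^2u(0)t|\le C$ for unit $t\perp\nu$. The origin was arbitrary and $\Delta u\ge-C$, so (3.9) follows.

Finally, $v_\nu\ge c-C|x|^2$ on $\partial\Omega$ and $Lv_\nu\le C\mathcal F/\sqrt v$. Thus $v_\nu\ge c-C(\psi+\sqrt v)$ in $\Omega$, which proves the last assertion. ∎

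## 4. A weak interior estimate on an arbitrary domain

Put
$$
M=\max\Big\{1,\ \max_{\partial\Omega}\lambda_{\max}(D^2u)\Big\}.
$$

**Lemma 3.** *For every $\eta>0$ there is $C_\eta$ such that, on $\overline\Omega$ and for all $\xi$,*
$$
D^2u(\xi,\xi)\le CM\rho_\xi^2+(\eta M+C_\eta)|\xi|^2 .
$$
*Here $C$ is independent of $\eta$. In particular, $|D^2u|\le CM$.*

*Proof.* For $s\in(0,1)$, let $p=\rho+s$ and $w=v+s$. These are uniformly comparable. Define the positive quadratic form
$$
B(x,\xi)=\omega\rho_\xi^2+\kappa w^{1-\alpha}|\xi|^2,\qquad \omega=w^\alpha p^{-2\alpha}.
$$
The constants $\kappa\ge1$ and $\alpha\in(0,\frac12)$ will be independent of $s$. When $v=\rho$, this is a weight of Krylov's type [Kr, ITW, Zh].

Let $\Lambda$ be the least number such that
$$
D^2u(\xi,\xi)+|\nabla u|^2|\xi|^2\le\Lambda B(x,\xi)\quad\text{for all }x,\xi. \tag{4.1}
$$
We have $B\le Cs^{-\alpha}\rho_\xi^2+C\kappa|\xi|^2$. So it suffices to prove $\Lambda\le Ms^\alpha+C_s$ and then take $s$ small.

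Equality holds in (4.1) at some $(x_0,\xi)$ with $|\xi|=1$. If $x_0\in\partial\Omega$, the required bound follows from (3.9). Suppose $x_0\in\Omega$ and $\Lambda$ is large in terms of $s$. Extend $\xi$ by
$$
\xi(x)=\xi+r(x-x_0),\qquad r=\frac{\alpha\rho_\xi}{2p}(x_0).
$$
We apply $L$ to both sides of (4.1) at $x_0$. Write $\|y\|^2=a(y,y)$.

**The right side.** Put $z=\nabla\rho\cdot\xi(x)$, $\mathbf p=\nabla\log p$ and $\mathbf w=\nabla\log w$. At $x_0$,
$$
\nabla z=\tfrac\alpha2z\,\mathbf p+O(1),\qquad Lz=\alpha z\frac{L\rho}p+O(\mathcal F),\qquad \nabla\omega=\alpha\omega(\mathbf w-2\mathbf p),
$$
$$
\frac{L\omega}\omega=\alpha\frac{Lv}w-2\alpha\frac{L\rho}p-\alpha\|\mathbf w\|^2+2\alpha\|\mathbf p\|^2+\alpha^2\|\mathbf w-2\mathbf p\|^2.
$$
In the expansion
$$
L(\omega z^2)=z^2L\omega+4z\,a(\nabla\omega,\nabla z)+2\omega\|\nabla z\|^2+2\omega zLz,
$$
the two terms containing $L\rho/p$ cancel. With $J=z^2(\|\mathbf w\|^2+\mathcal F/w)$, we obtain
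$$
\omega^{-1}L(\omega z^2)\le(-c\alpha+C\alpha^2)J+C\alpha z^2\|\mathbf p\|^2+C\mathcal F.
$$
Similarly,
$$
w^\alpha L\big(w^{1-\alpha}|\xi(x)|^2\big)\le(1-\alpha)Lv+4w|r|\,\|\mathbf w\|\|\xi\|+2wr^2\mathcal F\le-c\mathcal F+C\alpha^2J.
$$
View $B$ as a matrix. Then $B\xi=\omega pz\,\mathbf p+\kappa w^{1-\alpha}\xi$, so
$$
z^2\|\mathbf p\|^2\le C\kappa^2\mathcal F+C_s\|B\xi\|^2.
$$
Since $\omega$ is comparable to $w^{-\alpha}$, these inequalities combine to give
$$
w^\alpha L[B(x,\xi(x))]\le(C-c\kappa+C\alpha\kappa^2)\mathcal F+(C\kappa\alpha^2-c\alpha)J+C_s\|B\xi\|^2.
$$
Fix $\kappa$ large and then $\alpha$ small. We get
$$
L[B(x,\xi(x))]\le-c\mathcal F+C_s\|B\xi\|^2. \tag{4.2}
$$

**The left side.** Let $A=D^2u(x_0)$. We first check that
$$
|Lu_i|\le C\mathcal F,\qquad Lu_{\xi\xi}\ge-C_s\mathcal F, \tag{4.3}
$$
where $\xi$ is held constant. This is clear in Case B.

In Case A, (4.1) shows that $S=A(\xi,\xi)\ge c_s\Lambda\ge1$ and $|A|\le C_sS$. By (2.1), $\Theta\ge c$, so $1/g\le C\mathcal F$. This gives the first bound. The first derivative condition at $x_0$ gives $|u_{\xi\xi\xi}|\le C_sS$. Therefore (H2) and (2.2) hold with $b=\xi\otimes\xi$, $X=D^2u_\xi$ and $C_0=C_s$. Lemma 1(a) and (3.7) give the second bound.

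Put $\mathcal G=\operatorname{tr}(aA^2)$. By (4.3), $L$ of the left side of (4.1) is at least
$$
Lu_{\xi\xi}+4rLu_\xi+2r^2Lu+2\mathcal G+2\sum_i u_iLu_i+8r\,a(A\nabla u,\xi)\ \ge\ \mathcal G-C_s\mathcal F.
$$
Here we used $|Lu|+|a(A\nabla u,\xi)|\le C\sqrt{\mathcal F\mathcal G}$.

Extremality in $\xi$ gives $A\xi+|\nabla u|^2\xi=\Lambda B\xi$. Hence
$$
\mathcal G\ge\|A\xi\|^2\ge\tfrac12\Lambda^2\|B\xi\|^2-C\mathcal F.
$$
The maximum principle and (4.2) now yield
$$
0\ge(\tfrac12\Lambda^2-C_s\Lambda)\|B\xi\|^2+(c\Lambda-C_s)\mathcal F.
$$
Thus $\Lambda\le C_s$. The last assertion of the lemma follows from $\Delta u\ge-C$. ∎

## 5. The boundary estimate

It remains to bound $M$. Let $\varepsilon>0$ be small in terms of the data. Suppose, for a contradiction, that $M$ is sufficiently large in terms of the data and $\varepsilon$. Constants without a subscript are independent of $\varepsilon$.

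Put the origin at a boundary point where $M$ is attained, and set
$$
K=\varepsilon M,\qquad U=\Omega\cap\{|x|<\varepsilon^2\}.
$$
Let $e$ be a unit vector with $D^2u(0)e=Me$ and $e\cdot\nu\ge0$. By (3.9), $|e-\nu|\le C/M$. The function $u_{ee}|_{\partial\Omega}$ is maximal at $0$, so
$$
u_{eet}(0)=0\qquad(t\perp\nu). \tag{5.1}
$$
Subtract the same linear function from $u$ and $\underline u$ so that $\nabla u(0)=0$. By (3.9) and Lemma 3,
$$
|\nabla u|\le C|x|+CM\rho\quad\text{in }U. \tag{5.2}
$$

### The test function

Write $a_0=a(0)/\operatorname{tr}a(0)=\sum_{j=1}^da_je_j\otimes e_j$ in an orthonormal eigenbasis. Decompose
$$
\sqrt{a_j}\,e_j=t_j+c_je,\quad t_j\perp\nu,\qquad\text{and put}\quad \gamma=\sum_j c_j^2=\frac{a_0(\nu,\nu)}{(e\cdot\nu)^2}.
$$
At the origin, $D^2v=M\nu\otimes\nu+O(1)$ and $Lv\le-c\mathcal F$. Therefore
$$
0<\gamma\le C/M,\qquad \mathcal F(0)\le C\operatorname{tr}a(0). \tag{5.3}
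$$
Let $\tau_j=t_j+P_jx$ be associated with $t_j$. Define
$$
Z=\sum_j P_j\tau_j,\qquad W=\sum_j\tau_j\tau_ju=\sum_j D^2u(\tau_j,\tau_j)+Zu,
$$
$$
H=Z(0)\cdot\nu=-\sum_j D^2\rho(0)(t_j,t_j).
$$
At the origin,
$$
-c\ge a_0\cdot D^2v=-qH+2\sum_j c_jD^2v(t_j,e)+\gamma v_{ee}\ge-qH-C\sqrt\gamma .
$$
Hence $c\le H\le C$.

On $\partial\Omega$, with $\nabla_T$ denoting the tangential gradient,
$$
D^2v=qD^2\rho+\nabla_Tq\otimes\nabla\rho+\nabla\rho\otimes\nabla_Tq+v_{\rho\rho}\nabla\rho\otimes\nabla\rho.
$$
By (3.9), $|\nabla_Tq|\le C$. Also $\tau_j\rho=O(|x|^2)$ and $\tau_j\tau_j\rho=O(|x|)$. It follows that, on $\partial\Omega$,
$$
W=\sum_j\tau_j\tau_j\big(\underline u+q(0)\rho\big)+O(|x|^2+M|x|^4).
$$
The sum on the right has bounded $C^2$ norm. Let $\ell$ be its affine Taylor polynomial at $0$. Then $\ell$ has bounded coefficients, $\ell(0)=W(0)$, and
$$
|W-\ell|\le\tfrac18K\psi\quad\text{on }\partial\Omega\cap\overline U. \tag{5.4}
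$$
Set
$$
\Phi=W-\ell+\gamma\big(\max\{u_{ee},M/2\}-M\big).
$$
Then $\Phi(0)=0$. We claim that $\Phi\le K\psi$ on $\partial U$. On $\partial\Omega$ this follows from (5.4). On $\{|x|=\varepsilon^2\}$, Lemma 3 with $\eta=\varepsilon^8$ and (5.3) give $\Phi\le C\varepsilon^8M+C_\varepsilon$, whereas $K\psi\ge c\varepsilon^5M$.

**Proposition 4.** *$\Phi\le K\psi$ in $U$.*

*Proof of Theorem C, assuming Proposition 4.* Near $0$ we have $u_{ee}>M/2$, and $e$ points into $\Omega$. Hence
$$
W_e(0)+\gamma u_{eee}(0)\le C+CK.
$$
Since $\nabla u(0)=0$,
$$
W_e(0)=\sum_j u_{t_jt_je}+2\sum_j D^2u(t_j,P_je)+Me\cdot Z(0)\ge\sum_j u_{t_jt_je}+HM-C.
$$
By (5.1), (3.5) and (5.3), at the origin
$$
\sum_j u_{t_jt_je}+\gamma u_{eee}=a_0\cdot D^2u_e\ge-C.
$$
Together these give $cM\le C+C\varepsilon M$. This is impossible for small $\varepsilon$ and large $M$. So $M$ is bounded, and Lemma 3 completes the proof. ∎

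## 6. Proof of Proposition 4

Suppose $\Phi-K\psi$ has a positive maximum at $x_*\in U$. Define a constant field by
$$
\tau_0=\begin{cases}\sqrt\gamma\,e&\text{if }u_{ee}(x_*)\ge M/2,\\ 0&\text{otherwise,}\end{cases}
$$
and let $P_0=0$. The smooth function
$$
\sum_{j=0}^d\tau_j\tau_ju-\ell-K\psi \tag{6.1}
$$
has a maximum at $x_*$, and its value there exceeds $\gamma M/2$. In particular,
$$
\sum_{j=0}^dL(\tau_j\tau_ju)\le-cK\mathcal F\quad\text{at }x_*. \tag{6.2}
$$
In Case B this contradicts (3.6). **From now on we are in Case A.**

By (3.8), $Z(0)=H\nu$. So (5.2) gives
$$
|Zu-Hu_\nu|\le C|x||\nabla u|\le\tfrac18K\psi\quad\text{in }\overline U. \tag{6.3}
$$
The matrix $a_0$ commutes with $D^2u(0)$, whose eigenvalue $M$ is simple. We may therefore take $e_1=e$. Then
$$
t_1=0,\qquad a_1\le\gamma,\qquad t_i\cdot t_j=a_i\delta_{ij}+c_ic_j\quad(i,j\ge2). \tag{6.4}
$$

### Positivity

The next lemma passes to an auxiliary boundary point at which the Hessian is much smaller than $M$. This device is in the spirit of Trudinger [Tr].

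**Lemma 5.** *The function $E=\ell-Hu_\nu+\frac12K\psi$ satisfies*
$$
\min_{\overline U}E\ge\frac cK\sum_{j=1}^n(\ell_{t_j})^2-CK\gamma .
$$

*Proof.* In $U$ we have $\rho_\nu>0$, so (3.5) gives $LE<0$. On $\{|x|=\varepsilon^2\}$ we have $E\ge c\varepsilon^5M-C>E(0)$. Thus the minimum is attained at a point $y\in\partial\Omega$ with $|y|<\varepsilon^2$.

Put $\hat\nu=\nabla\rho(y)$ and $A_1=D^2u(y)$. The inequality $E_{\hat\nu}(y)\ge0$ gives $A_1(\nu,\hat\nu)\le CK$. By (3.9),
$$
|A_1|\le CK.
$$

Let $\hat\tau_j$ be the orthogonal projection of $\tau_j(y)$ to $\hat\nu^\perp$. Then $\hat\tau_j=\tau_j(y)+O(|y|^2)$. Since $\nu\cdot y=O(|y|^2)$, formulas (3.8) and (6.4) give
$$
\hat\tau_i\cdot\hat\tau_j=a_i\delta_{ij}+O(\gamma+|y|^2)\qquad(i,j\ge2).
$$
This Gram matrix has the same eigenvalues as $\sum_j\hat\tau_j\otimes\hat\tau_j$ on $\hat\nu^\perp$. Hence there is an orthonormal basis $\hat e_2,\dots,\hat e_n$ of $\hat\nu^\perp$ with
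$$
\sum_{j\ge2}\hat\tau_j\otimes\hat\tau_j=\sum_{j\ge2}\big(a_j+O(\gamma+|y|^2)\big)\,\hat e_j\otimes\hat e_j. \tag{6.5}
$$
The matrix $\hat a=a_1\hat\nu\otimes\hat\nu+\sum_{j\ge2}a_j\hat e_j\otimes\hat e_j$ is orthogonally conjugate to $a_0$. By (G3), every such conjugate pairs nonnegatively with $A_1$. In particular, $I_0:=\hat a\cdot A_1\ge0$.

By (3.9), $A_1$ is bounded on unit tangent vectors. Using (5.4), (6.3) and (6.5), we find
$$
E(y)\ge\sum_{j\ge1}A_1(\tau_j,\tau_j)+\tfrac14K\psi(y)\ge I_0+cK|y|^2-CK\gamma. \tag{6.6}
$$

Next put $p_j=A_1(\hat e_j,\hat\nu)=O(1)$. Rotating $\hat a$ through an angle $\phi$ in the plane of $\hat e_j$ and $\hat\nu$ gives
$$
0\le I_0+(a_j-a_1)\Big[2p_j\sin\phi\cos\phi+\big(A_1(\hat\nu,\hat\nu)-A_1(\hat e_j,\hat e_j)\big)\sin^2\phi\Big].
$$
Take $\tan\phi=-p_j/(CK)$ with $C$ large. This yields $(a_j-a_1)p_j^2\le CKI_0$. By (6.5),
$$
\sum_j A_1(\hat\tau_j,\hat\nu)^2\le CKI_0+C(\gamma+|y|^2).
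$$

Finally, $\hat\tau_j\cdot\nabla E(y)=0$ and $\hat\tau_j\cdot\nabla\psi(y)=O(|y|)$. So
$$
\ell_{t_j}=HA_1(\hat\tau_j,\hat\nu)+O(K|y|).
$$
Therefore $\sum_j(\ell_{t_j})^2\le CK(I_0+K|y|^2+\gamma)$. Together with (6.6), this proves the lemma. ∎

### The contradiction at $x_*$

All quantities below are evaluated at $x=x_*$. Put
$$
A=D^2u,\quad b=\sum_{j=0}^n\tau_j\otimes\tau_j,\quad S=b\cdot A,\quad N^2=\sum_{j=0}^n|A\tau_j|^2,\quad X_j=D^2(\tau_ju).
$$
The lower bound for the value of (6.1), together with (6.3), gives $S\ge E+\frac38K\psi+\frac12\gamma M$. Since $K=\varepsilon M$ and $\varepsilon$ is small, Lemma 5 yields
$$
S\ge c\Big(K\psi+\gamma M+K^{-1}\sum_{j\ge1}(\ell_{t_j})^2\Big). \tag{6.7}
$$

Let $\zeta=\nabla(\ell+K\psi)$. By Lemma 2, $cK\le|\zeta|\le CK$, and
$$
|\tau_j\cdot\zeta|\le|\ell_{t_j}|+CK\sqrt\psi\qquad(j\ge1).
$$
Also $|\tau_0\cdot\zeta|\le CK\sqrt\gamma$. By (5.2) and $\rho\le\varepsilon^2$, we have $|\nabla u|\le CK\sqrt\psi$. So (6.7) implies
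$$
|\tau_j\cdot\zeta|+|\nabla u|\le C\sqrt{KS}\qquad(0\le j\le n). \tag{6.8}
$$

Let $V=\sum_jD^3u(\tau_j,\tau_j,\cdot)$. The gradient of (6.1) vanishes, so
$$
\zeta=V+2\sum_j P_j^TA\tau_j+AZ+O(|\nabla u|).
$$
In particular $|V|\le CM$. Moreover $X_j=D^3u(\tau_j,\cdot,\cdot)+AP_j+P_j^TA$, and therefore
$$
b\cdot X_j=V\cdot\tau_j+2\sum_iA(P_j\tau_i,\tau_i).
$$
Combining these identities with (6.8), we obtain
$$
\Big|\zeta-\sum_j X_j\tau_j\Big|\le C(1+|A|), \tag{6.9}
$$
$$
|b\cdot X_j|\le C(\sqrt{KS}+N),\qquad |b\cdot X_j|\le CM,\qquad |b\cdot X_0|\le C\sqrt\gamma\,M. \tag{6.10}
$$

We now verify the hypotheses of Lemma 1 for each $X_j$, with $\xi_i=\tau_i$ and $C_0=C_\varepsilon$. Recall that $\beta(X_j)=\tau_jg$.

* Let $j\ge1$. By (3.4), $|\tau_jg|\le C\sqrt g+C|x|^2$. Either (H1) holds, or $|\tau_jg|\le C|x|^2\le C\min(1,S/K)$. In the second case, (H2) follows from $S\le C|A|$ and (6.10).
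* Let $j=0$. If $\tau_0=0$, then (H1) is trivial. Otherwise $|A|\ge M/2$, $|\tau_0g|\le C\sqrt\gamma$ and $S\ge c\gamma M$. So (H2) follows from (6.10).
* Let $k=2$. Then $a_0=(I-D^2u(0)/\Delta u(0))/(n-1)$. Identity (2.6) at the origin shows that $a_0$ is within $C\sqrt\gamma$ of $(I-\nu\otimes\nu)/(n-1)$. Also $|b-a_0|\le C(\sqrt\gamma+|x|)$. Since $\gamma+|x|^2\le CS/K\le C_\varepsilon S/|A|$, condition (2.2) holds.

By (6.2) and (3.7),
$$
\sum_j Q(X_j)\le C-cK\Theta .
$$
Lemma 1(a) gives $Q(X_j)\ge-C_\varepsilon(1+\Theta)$ for every $j$. For large $M$, these inequalities force $\Theta\le1$, and then $Q(X_j)\le C_\varepsilon$ for every $j$.

By (2.1), $|A|\le C$. By (6.10) and Lemma 1(b), $|X_j\tau_j|\le C_\varepsilon\sqrt K$. Thus (6.9) gives
$$
cK\le|\zeta|\le C_\varepsilon\sqrt K,
$$
which is false for large $M$. This proves Proposition 4, and with it Theorem C. ∎

## 7. Proofs of Theorems A and B

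A uniformly $(k-1)$-convex domain has a defining function, negative inside, whose Hessian lies in $\Gamma_k$ on $\overline\Omega$ [CNS]. It is built from the distance function, so it is $C^{3,1}$. Adding a large multiple of it to $\varphi$ shows that assumption 1 of Theorem A implies assumption 2. We treat the two theorems together, taking $G=\sigma_k^{1/k}$, $h=f^{1/k}$ and $\chi=0$ for Theorem A.

**Smooth nondegenerate data.** Suppose the data are smooth and $h>0$. Apply the continuity method to the right-hand sides
$$
(1-s)\,G(\lambda(\chi+\mathcal H\underline u))+sh,\qquad 0\le s\le1.
$$
The implicit function theorem gives openness, and solvability on some interval $[0,s_0]$. On $[s_0,1]$ the subsolution is uniformly strict, so Theorem C (Case B) bounds the real Hessian. The eigenvalues then stay in a compact subset of $\Gamma$, and the equation is uniformly elliptic. The global Evans–Krylov and Schauder estimates [GT, Chapters 6 and 17] give closedness. Hence a smooth solution exists.

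**Existence in general.** Exhaust $\Omega$ by smooth domains $\Omega_i\Subset\Omega$ with uniformly bounded $C^4$ geometry. Mollify $\underline u$ and $\chi$. Mollify $g=f^{1/(k-1)}$ for Theorem A, or $h$ for Theorem B, and add $1/i$.

All norms in Theorem C remain bounded, and (3.2) holds with a fixed $\delta$ for large $i$. Let $u_i$ be the smooth solution on $\Omega_i$ whose boundary values are those of the mollified subsolution. Theorem C, in Case A or Case B respectively, gives
$$
\|u_i\|_{C^2(\overline{\Omega_i})}\le C.
$$
A subsequence converges in $C^1_{\rm loc}$ to a function $u\in C^{1,1}(\overline\Omega)$ with the required boundary values. By stability, $u$ is an admissible viscosity solution. It therefore satisfies the equation wherever it is twice differentiable, hence almost everywhere.

**Uniqueness.** Let $u_1,u_2$ be two solutions, and put $w=(1-s)u_1+s\underline u$ for $s\in(0,1)$. By concavity, $G(\lambda(\chi+\mathcal Hw))\ge h+cs$ almost everywhere.

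Suppose $w-u_2$ has a positive maximum. It is then interior. Jensen's lemma [CIL, Lemma A.3] gives a sequence of points at which both differential relations hold and $D^2w\le D^2u_2+o(1)I$. This contradicts the monotonicity of $G$ and its uniform continuity on bounded subsets of $\overline\Gamma$. Hence $w\le u_2$. Letting $s\to0$ and exchanging $u_1$ and $u_2$ gives $u_1=u_2$. ∎
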